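\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\sp}{\mathrm{Sp}}
\newcommand{\fun}{\mathrm{Fun}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\End}{\mathrm{End}}

\begin{document}

\title{An asymptotic form of the telescope conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that the asymptotic rate at which the powers of an element of a
$T(n)$-local ring spectrum tend to zero is computed by Morava $E$-theory. In
particular, the kernel of $K(n)$-localization consists of quasi-nilpotent
elements; for $n \geq 2$ we show that these need not be nilpotent. As
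applications, $K(n)$-localization detects the vanishing of Tate constructions of
$T(n)$-local rings and the compactness of dualizable objects, and we find the
optimal linear rate in Kuhn's Tate vanishing theorem for $C_p$.
\end{abstract}

\section{Introduction}

Fix a prime $p$ and a height $n \geq 1$, and let $\sp$ be the $\infty$-category
of $p$-local spectra.\footnote{A \emph{ring} will mean a homotopy associative
and unital ring spectrum. We write $L_n^f$ and $L_n$ for localization at
$T(0) \vee \dots \vee T(n)$ and $K(0) \vee \dots \vee K(n)$, respectively.}
There are two candidates for its $n$th monochromatic layer, $L_{T(n)}\sp$ and
$L_{K(n)}\sp$. The second is accessible through Morava $E$-theory $E = E_n$. The
first is strictly larger when $n \geq 2$, by the disproof of the telescope
conjecture by Burklund--Hahn--Levy--Schlank \cite{BHLS}.

One would therefore like to know how much of $L_{T(n)}\sp$ can still be read off
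from $E$-theory. The two categories share some of their most striking features.
Tate constructions for finite groups vanish $T(n)$-locally, by a theorem of Kuhn
\cite{Kuh04} of which Clausen--Mathew \cite{CM} gave a short proof, and
Carmeli--Schlank--Yanovski \cite{CSY} extended this to $\pi$-finite spaces. The
basic means of comparing them is the following case of the nilpotence theorem.

\begin{theorem}[{Compare Devinatz--Hopkins--Smith \cite{DHS}, Hopkins--Smith \cite{HS}}]
\label{nilp}
Let $R$ be a $T(n)$-local ring and $M$ a finite ring of type $n$. An element of
$\pi_*(M \otimes R)$ is nilpotent if and only if its image in
$\pi_*(M \otimes L_{K(n)}R)$ is nilpotent.
\end{theorem}

This describes $R$ only modulo an ideal of definition. Let $J$ be the fiber of
the unit $S \to M$. Then $R$ is complete for the filtration by the
$J^{\otimes N} \otimes R$, and we write $\ord(x)$ for the filtration degree of
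$x \in \pi_* R$. Theorem~\ref{nilp} decides whether the limit
$$\nu(x) = \lim_{m \to \infty} \frac{\ord(x^m)}{m} \in [0, \infty]$$
is positive, but says nothing about its value. The number $\nu(x)$ is the
analog of the asymptotic Samuel function of commutative algebra, and
$p^{-\nu(x)}$ that of the spectral radius in a Banach algebra. We call $x$
\emph{quasi-nilpotent} if $\nu(x) = \infty$.

In this note, we prove that $\nu(x)$ is the same whether it is computed in $R$,
in $L_{K(n)}R$, or in the completed $E$-homology of $R$ (Theorem~\ref{main}).
Thus the telescope conjecture holds for spectral radii, and every element killed
by $K(n)$-localization is quasi-nilpotent. For general rings this cannot be
improved to nilpotence: for each $n \geq 2$ there is a $T(n)$-local ring with a
non-nilpotent element which vanishes $K(n)$-locally (Theorem~\ref{sharp}).

Although the statement is asymptotic, it has exact consequences. A $T(n)$-local
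ring and its $K(n)$-localization have the same largest height below $n$. The Tate
construction $R^{tC_p}$ vanishes in $\sp$ if and only if $(L_{K(n)}R)^{tC_p}$ does.
A dualizable $T(n)$-local spectrum is compact if and only if it is compact
$K(n)$-locally. We also make Kuhn's theorem for $C_p$ quantitative, with the
optimal constant. We do not settle the question which motivated this work, whether the kernel of
$\pi_* L_{T(n)}S \to \pi_* L_{K(n)}S$ consists of nilpotent elements; see
Remark~\ref{open}.

The proof rests on the fact that the length of a filtration is additive, rather
than multiplicative, under tensor products. This allows one to give up a small
proportion of $J$-adic precision in exchange for Adams--Novikov filtration. The
sublinear vanishing curve of Hopkins--Smith then shows that an arbitrarily small
proportion is enough.

Several of the ingredients have been used elsewhere. Exponents of nilpotence and
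the vanishing curve are discussed by Mathew \cite{Mat18}, and Burklund \cite{Bur}
used the curve to bound torsion in the stable stems. The closest work we know is
that of Burklund--Hausmann--Levy--Meier \cite{BHLM}. They use a forthcoming
theorem of Burklund, that $S \to MU$ is pro-descendable, to compute periodic self
maps of finite $G$-spectra up to taking powers. Their asymptotic bounds for such
maps are closely related to Corollary~\ref{rate}, and Proposition~\ref{BP} is in
the spirit of Burklund's theorem. The role of completions in controlling
specializations, which is behind Corollary~\ref{height}, is the subject of
Balmer--Sanders \cite{BS}.

\section{The proof}

We say that a map $g \colon A \to S$ \emph{kills} a spectrum $X$ if
$g \otimes X \colon A \otimes X \to X$ is null. Then $g$ also kills
$X \otimes Y$ for every $Y$, and every composite $A \to S \to X$ is null. The
first part of the next lemma is the familiar ghost lemma (cf.\ \cite{Chr}).

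\begin{lemma}\label{level}
Let $X$ and $X'$ have finite filtrations with $l$ and $l'$ layers, respectively.
\begin{enumerate}
\item If $g$ kills each layer of $X$, then $g^{\otimes l}$ kills $X$.
\item If $g$ kills the tensor product of each layer of $X$ with each layer of
$X'$, then $g^{\otimes (l + l' - 1)}$ kills $X \otimes X'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X_0 \to X \to X_1$ be a cofiber sequence, and suppose that
$g_i \colon A_i \to S$ kills $X_i$. Then $g_1 \otimes X$ lifts to a map
$A_1 \otimes X \to X_0$, so $g_0 \otimes g_1 \otimes X$ factors through
$g_0 \otimes X_0 = 0$. This gives 1 by induction. The tensor product filtration on
$X \otimes X'$ has $l + l' - 1$ layers, each a finite sum of tensor products of
layers. So 2 follows from 1.
\end{proof}

In particular, the spectra killed by some tensor power of $g$ form a thick ideal.

A \emph{weak ring} is a spectrum $B$ with a map $\eta \colon S \to B$ such that
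$\eta \otimes B$ is split injective. Equivalently, the fiber
$j_B \colon J_B \to S$ of $\eta$ kills $B$. We write $B_N$ for the cofiber of
$j_B^{\otimes N}$. It has a filtration with the $N$ layers
$J_B^{\otimes i} \otimes B$, $0 \leq i < N$, so it is killed by $j_B^{\otimes N}$.

Throughout, let $M$ be a finite weak ring of type $n$, for instance
$DF \otimes F$ for a finite spectrum $F$ of type $n$. We abbreviate $j_M$ to
$j \colon J \to S$. By the thick subcategory theorem, every finite spectrum of type
$\geq n$ is killed by a power of $j$.

\begin{definition}
Let $R$ be a ring and $x \in \pi_* R$. We let $\ord_R(x) \in [0, \infty]$ be the
supremum of the $N$ such that $x$ maps to zero in $\pi_*(M_N \otimes R)$, i.e., such
that $x$ lifts to $J^{\otimes N} \otimes R$. We set
$$\nu_R(x) = \sup_m \frac{\ord_R(x^m)}{m}.$$
\end{definition}

Since $\ord_R(xy) \geq \ord_R(x) + \ord_R(y)$, the supremum is a limit and
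$\nu_R(x^k) = k \nu_R(x)$. Ring maps can only increase $\ord$ and $\nu$. If $M'$ is
another choice, then $j^{\otimes c}$ kills $M'$ for some $c$, so that
$j^{\otimes cN}$ kills $M'_N$. Hence quasi-nilpotence does not depend on $M$.

The following proposition is the heart of the matter.

\begin{proposition}\label{trade}
Let $B$ be a weak ring and $N \geq 1$, and let $\pi \colon P \to S$ be the fiber of
$S \to M_N \otimes B$. Then for all $a, r \geq 1$, the map
$\pi^{\otimes (a + r - 1)}$ kills $M_{Na} \otimes B_r$.
\end{proposition}
\begin{proof}
Both $M_N$ and $B$ are weak rings, hence so is $M_N \otimes B$. That is, $\pi$
kills $M_N \otimes B$. Now $M_{Na}$ has a filtration with the $a$ layers
$J^{\otimes Ni} \otimes M_N$, and $B_r$ has one with the $r$ layers
$J_B^{\otimes i} \otimes B$. Apply part 2 of Lemma~\ref{level}.
\end{proof}

We will combine this with three known facts.

\begin{theorem}[Compare Hopkins--Smith, Hopkins--Ravenel, Ravenel]\label{known}
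\leavevmode
\begin{enumerate}
\item There is a function $h(d) = o(d)$, with values in the positive integers, such that
for every connective spectrum $X$ and every $i \leq d$, the map
$\pi_i X \to \pi_i (BP_{h(d)} \otimes X)$ is injective.
\item There is an $r$ such that $j_E^{\otimes r}$ kills every $L_n$-local spectrum.
\item The map $BP \otimes L_n^f S \to BP \otimes L_n S$ is an equivalence.
\end{enumerate}
\end{theorem}

Here $BP_r$ is the cofiber of $j_{BP}^{\otimes r}$, as above. Thus the first statement
says that an element of $\pi_i X$ of Adams--Novikov filtration at least $h(d)$ is zero.
It is a consequence of the nilpotence theorem; see \cite[Sec.~3]{Mat18} and
\cite[App.~B]{BHS}. The second is the descendability of $L_n S \to E$
\cite[Ch.~8]{Rav92}, \cite[Sec.~4]{Mat16}. The third is the telescope conjecture for
$BP$-modules \cite{Rav93}.

\begin{proposition}\label{BP}
For every ring $R$ and $x \in \pi_* R$, we have
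$\nu_R(x) = \nu_{BP \otimes R}(x)$. If $R$ is $L_n$-local, then also
$\nu_R(x) = \nu_{E \otimes R}(x)$.
\end{proposition}
\begin{proof}
Let $B$ be $BP$ or $E$, respectively. We have $\nu_R \leq \nu_{B \otimes R}$. For the
converse, it suffices to show that if $x$ maps to zero in
$M_N \otimes B \otimes R$, then $\nu_R(x) \geq N$; one then applies this to the powers
of $x$. In the notation of Proposition~\ref{trade}, such an $x$ lifts to
$P \otimes R$, and $x^m$ lifts to $P^{\otimes m} \otimes R$.

Suppose first that $B = E$, and take $r$ as in part 2 of Theorem~\ref{known}. By
Proposition~\ref{trade}, the element $x^{a + r - 1}$ maps to zero in
$M_{Na} \otimes E_r \otimes R$, where $E_r$ denotes the cofiber of $j_E^{\otimes r}$.
Since $R \to E_r \otimes R$ is split injective, $\ord_R(x^{a+r-1}) \geq Na$. Now let
$a \to \infty$.

Next suppose that $B = BP$. As $P$ is a filtered colimit of finite spectra, there is a
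finite spectrum $Q$ with a map $Q \to P$ such that $x$ lifts to $Q \otimes R$. Since
$Q$, $J$ and $M$ are finite, there is an integer $d$ such that
$$X_{m,a} = \Sigma^{dm} (DQ)^{\otimes m} \otimes M_{Na}$$
is connective whenever $1 \leq a \leq m$. For $m$ large, put $r = h(dm) \leq m$ and
$a = m - r + 1$. The composite
\begin{equation}\label{composite}
Q^{\otimes m} \to P^{\otimes m} \to S \to M_{Na}
\end{equation}
is adjoint to an element of $\pi_{dm} X_{m,a}$. By Proposition~\ref{trade}, this element
maps to zero in $BP_r \otimes X_{m,a}$, so it is zero by part 1 of
Theorem~\ref{known}. Thus \eqref{composite} is null. Since $x^m$ lifts to
$Q^{\otimes m} \otimes R$, we conclude that
$$\ord_R(x^m) \geq N \left( m - h(dm) + 1 \right).$$
Dividing by $m$ and letting $m \to \infty$ gives $\nu_R(x) \geq N$.
\end{proof}

Write $E^\vee R = L_{K(n)}(E \otimes R)$. We can now prove the main result. It applies
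in particular to $T(n)$-local rings, since these are $L_n^f$-local.

\begin{theorem}\label{main}
Let $R$ be an $L_n^f$-local ring and $x \in \pi_* R$. Then
$$\nu_R(x) = \nu_{L_{K(n)}R}(x) = \nu_{E^\vee R}(x).$$
In particular, if the image of $x$ in $\pi_* E^\vee R$ is nilpotent, then $x$ is
quasi-nilpotent.
\end{theorem}
\begin{proof}
By part 3 of Theorem~\ref{known}, we have $BP \otimes R \simeq BP \otimes L_n R$.
Proposition~\ref{BP} therefore gives
$$\nu_R(x) = \nu_{BP \otimes R}(x) = \nu_{BP \otimes L_n R}(x) = \nu_{L_n R}(x)
= \nu_{E \otimes L_n R}(x).$$
Each $M_N$ is finite of type $\geq n$, so $M_N \otimes L_n X \simeq M_N \otimes L_{K(n)}X$
for all $X$. Hence $\ord$ does not change on passing from $L_n R$ to $L_{K(n)}R$, or from
$E \otimes L_n R$ to $E^\vee R$.
\end{proof}

Next we show that quasi-nilpotence cannot be replaced by nilpotence.

\begin{theorem}\label{sharp}
For every $n \geq 2$, there are a $T(n)$-local $\mathbb{E}_1$-ring $R$ and a
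non-nilpotent element $x \in \pi_0 R$ which maps to zero in $\pi_0 L_{K(n)}R$.
\end{theorem}
\begin{proof}
Let $C$ be the tensor product of the fiber of $S \to L_{n-1}^f S$ with the fiber of
$L_n^f S \to L_n S$, and let $c \colon C \to L_n^f S$ be the natural map. Then $C$ is
$L_n^f$-local and $K(n)$-acyclic, the map $c \otimes C$ is an equivalence, and $C$ is a
filtered colimit of finite spectra $Y_\alpha$ of type $\geq n$. By \cite{BHLS}, we have
$C \neq 0$.

We claim that for all $m, e \geq 1$ there is an $\alpha$ such that the composite
$$Y_\alpha^{\otimes m} \to C^{\otimes m} \xrightarrow{p^e c^{\otimes m}} L_n^f S$$
is essential. Suppose not, and tensor with $C$. As $C^{\otimes (m+1)} \simeq C$ is the
colimit of the $Y_\alpha^{\otimes m} \otimes C$, multiplication by $p^e$ on $C$ is then a
phantom map. A composite of two phantom maps is null \cite{CS}, so $p^{2e} = 0$ on $C$.
The mapping spectrum $F(C, L_n^f S) \simeq \End(C)$ is the $C$-localization of the sphere.
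It is therefore a nonzero $T(n)$-local $\mathbb{E}_\infty$-ring in which $p^{2e} = 0$.
But an $\mathbb{E}_\infty$-ring in which $p$ is nilpotent is $K(n)$-acyclic \cite{MNN}, and
hence $T(n)$-acyclic by Theorem~\ref{nilp}. This contradiction proves the claim.

For each $m \geq 1$, choose a finite spectrum $Y_m$ of type $\geq n$ and a map
$u_m \colon Y_m \to C$ such that $p^{m^2} (c u_m)^{\otimes m}$ is essential. Since
$L_n^f$ and $L_{T(n)}$ agree on finite spectra of type $\geq n$, we may regard this as a
nonzero element of $\pi_0 L_{T(n)} (DY_m)^{\otimes m}$. Put $X = \bigoplus_m DY_m$, and let
$R$ be the $T(n)$-localization of the free $\mathbb{E}_1$-algebra on $X$. The $u_m$ define a
map $\bigoplus_m S \to L_{T(n)}(X \otimes C)$, which extends uniquely over the
$p$-completion of the source. We thus obtain an element
$$\sum_m p^m u_m \in \pi_0 L_{T(n)}(X \otimes C).$$
Let $x$ be its image under
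$L_{T(n)}(X \otimes C) \xrightarrow{c} L_{T(n)} X \to R$. Since $X \otimes C$ is
$K(n)$-acyclic, $x$ maps to zero in $L_{K(n)}R$. On the other hand, the projection
$X \to DY_m$ induces a ring map which takes $x$ to $p^m c u_m$. The component of the image
of $x^m$ in $L_{T(n)}(DY_m)^{\otimes m}$ is $p^{m^2}(c u_m)^{\otimes m} \neq 0$. So
$x^m \neq 0$ for all $m$.
\end{proof}

We turn to consequences of Theorem~\ref{main}. These all come from one observation:
a quasi-nilpotent element which is comparable to a generator of the ideal of definition
must be nilpotent. Note that $E^\vee R$ is $K(s)$-acyclic whenever $R$ or $L_{K(n)}R$ is,
since it receives ring maps from both.

\begin{corollary}\label{height}
Let $R$ be a $T(n)$-local ring and $0 \leq t \leq n$. Suppose that $E^\vee R$ is
$K(s)$-acyclic for $t \leq s < n$. Then for every finite spectrum $F$ of type $\geq t$, some
power of $j$ kills $F \otimes R$. In particular, $R$ is $K(s)$-acyclic for $t \leq s < n$.
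\end{corollary}
\begin{proof}
A spectrum $X$ killed by $j^{\otimes c}$ is a retract of $M_c \otimes X$, so it is
$K(s)$-acyclic for $s < n$. Thus the second assertion follows from the first. We prove the
first by descending induction on $t$, the case $t = n$ being clear.

Let $t < n$. By the thick subcategory theorem, it suffices to treat $A = DF \otimes F$ for
one $F$ of type $t$. By the periodicity theorem and the asymptotic uniqueness of self maps
\cite{HS}, there is a $v_t$-self map $v \in \pi_* A$ of $F$, of even degree, for which left
and right multiplication on $A$ are homotopic. (If $t = 0$, take $A = S$ and $v = p$.) Then
$v$ is central in the homotopy of $R' = A \otimes R$. The cofiber $A/v$ has type $t + 1$, so
by induction $R'/v$ is killed by some $j^{\otimes c}$. By Lemma~\ref{level}, $R'/v^N$ is killed
by $j^{\otimes cN}$. Consequently, an element $z \in \pi_* R'$ with $\ord(z) \geq cN$ is
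divisible by $v^N$.

The ring $E^\vee R' = A \otimes E^\vee R$ is $K(t)$-acyclic, and $v$ is nilpotent in
$K(s)_* A$ for every $s \neq t$, including $s = \infty$. By the nilpotence theorem \cite{HS},
$v$ is nilpotent in $\pi_* E^\vee R'$. So $v$ is quasi-nilpotent in $R'$ by
Theorem~\ref{main}, and there is an $m$ with $\ord(v^m) \geq c(m+1)$. It follows that
$$v^m (1 - vy) = 0$$
for some $y \in \pi_* R'$. Now $v$ acts nilpotently on the finite spectrum $M \otimes A$,
again by the nilpotence theorem. Hence right multiplication by $vy$ is nilpotent on
$M \otimes R'$. Since $R'$ is $M$-local, right multiplication by $1 - vy$ is an equivalence of
$R'$, and so $v^m = 0$. Therefore $R'$ is a retract of $R'/v^m$, which is killed by
$j^{\otimes cm}$.
\end{proof}

In what follows, Tate constructions are formed in $\sp$. We use Kuhn's theorem
\cite{Kuh04, CM} in the following form: if $X$ is an $L_n^f$-local spectrum with an action of
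a finite group $G$, then $M_N \otimes X^{tG} = 0$ for all $N$. We write
$\pi_0 E = W(k)[[u_1, \dots, u_{n-1}]]$ and $u_0 = p$, with the parameters and the coordinate
$x$ chosen so that
$$[p](x) = u_0 x +_F u_1 x^p +_F \dots +_F u_{n-1} x^{p^{n-1}} +_F x^{p^n}.$$
The ring $E^0(BC_p) = \pi_0 E[[x]]/[p](x)$ is free over $\pi_0 E$ on
$1, x, \dots, x^{p^n - 1}$.

\begin{corollary}\label{tate}
For a $T(n)$-local ring $R$ with trivial $C_p$-action, the following are equivalent:
\begin{enumerate}
\item $R^{tC_p} = 0$.
\item $(L_{K(n)}R)^{tC_p} = 0$.
\item The elements $u_0, \dots, u_{n-1}$ are nilpotent in $\pi_0 E^\vee R$.
\item Some power of $j$ kills $R$.
\end{enumerate}
\end{corollary}
\begin{proof}
The ring maps $R \to L_{K(n)}R \to E^\vee R$ show that 1 implies 2, and that 2 implies
$(E^\vee R)^{tC_p} = 0$. The latter says that some power $x^m$ vanishes in
$$\pi_0 (E^\vee R)^{hC_p} = \pi_0 E^\vee R \otimes_{\pi_0 E} E^0(BC_p).$$
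So the coordinates of $x^m$ in the above basis vanish in $\pi_0 E^\vee R$. Over the residue field
of any non-maximal prime of $\pi_0 E$, the Weierstrass polynomial of $[p](x)$ is not
$x^{p^n}$, so it has a nonzero root. These coordinates therefore generate an ideal whose radical
contains the maximal ideal, and 3 follows.

If 3 holds, then $E^\vee R$ is $K(s)$-acyclic for all $s < n$, and Corollary~\ref{height} gives 4.
Finally, if $j^{\otimes c}$ kills $R$, then $R^{tC_p}$ is a retract of
$M_c \otimes R^{tC_p} = 0$.
\end{proof}

\begin{corollary}\label{compact}
A dualizable object $Y$ of $L_{T(n)}\sp$ is compact if and only if $L_{K(n)}Y$ is compact in
$L_{K(n)}\sp$.
\end{corollary}
\begin{proof}
In either category, the compact objects form the thick subcategory generated by the localization
of $M$. This gives one implication. Conversely, if $L_{K(n)}Y$ is compact, then a power of $j$
kills it, and hence kills $\End(L_{K(n)}Y) \simeq L_{K(n)}\End(Y)$. By Corollary~\ref{height},
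some $j^{\otimes c}$ kills $\End(Y)$, so it kills $Y$. Then $Y$ is a retract of
$M_c \otimes Y$, which is compact since $Y$ is dualizable.
\end{proof}

Let $\lambda$ be a faithful complex character of $C_p$. By Kuhn's theorem, for each $N$ there is
a least integer $e(N)$ such that the map
$$S^0 \to S^{e(N)\lambda} \otimes L_{T(n)}M_N$$
given by the Euler class and the unit is null in $\fun(BC_p, \sp)$. To compute its growth, we take $M$ to be a generalized
Moore spectrum which is a weak ring, with an equivalence of $E$-modules under $E$
\begin{equation}\label{moore}
E \otimes M \simeq E/u_0^{a_0} \otimes_E \dots \otimes_E E/u_{n-1}^{a_{n-1}}.
\end{equation}
One obtains such an $M$ by the usual construction \cite[Sec.~4]{HoSt}, replacing each self map by
a sufficiently high $p$-power iterate.

\begin{corollary}\label{rate}
With $M$ as in \eqref{moore}, we have
$$\lim_{N \to \infty} \frac{e(N)}{N} = \max_{0 \leq i < n} a_i (p^n - p^i).$$
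\end{corollary}
\begin{proof}
Let $\mu$ denote the right-hand side. Consider the $L_n^f$-local ring
$$R = \bigoplus_{m \geq 0} (S^{m\lambda} \otimes L_{T(n)}S)^{hC_p}$$
and its Euler class $a \in \pi_0 R$. By definition, $\ord_R(a^m) \geq N$ if and only if
$m \geq e(N)$. We must therefore show that $\nu_R(a) = 1/\mu$. After tensoring with $M_N$, Kuhn's
theorem identifies homotopy fixed points with homotopy orbits, which commute with tensoring with
$E$. By the Thom isomorphism, the order of $a^m$ in $E^\vee R$ is thus the order of $x^m$ in
$B = E^{hC_p}$. By Theorem~\ref{main}, we are reduced to showing that $\nu_B(x) = 1/\mu$.

In $\pi_0 B$, the element $x^{p^n}$ lies in the ideal generated by the $u_i x^{p^i}$ for $i < n$.
Iterating, we see that $x^m$ lies in the ideal generated by the monomials $\prod u_i^{m_i}$ with
$\sum m_i (p^n - p^i) > m - p^n$. Since $\ord(u_i^{a_i}) \geq 1$, such a monomial has order at least
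$\sum \lfloor m_i / a_i \rfloor \geq (m - p^n)/\mu - n$. Hence $\nu_B(x) \geq 1/\mu$.

For the other inequality, choose $i$ achieving the maximum, and let $Q^{(N)}$ be the tensor product over
$E$ of $E/u_i^{a_i N}$ and the $E/u_l$ for $l \neq i$. Each factor of $Q^{(1)}$ has a unital product
over $E$ \cite[Sec.~3]{Str}, and the unit of $Q^{(1)}$ factors through $E \otimes M$ by \eqref{moore}.
So $j$ kills $Q^{(1)}$, and $j^{\otimes N}$ kills $Q^{(N)}$, in both cases $E$-linearly. If
$\ord_B(x^m) \geq N$, it follows that $x^m$ vanishes in
$$\pi_0 (B \otimes_E Q^{(N)}) = V[[x]]/([p](x), u_i^{a_i N}),$$
where $V$ is the discrete valuation ring $\pi_0 E/(u_l : l \neq i)$, with uniformizer $u_i$. Over $V$ we
have $[p](x) = u_i x^{p^i} +_F x^{p^n}$, which has a root of valuation $1/(p^n - p^i)$ in a finite
extension. Evaluating at this root gives $m \geq a_i (p^n - p^i) N = \mu N$. Hence
$\nu_B(x) \leq 1/\mu$.
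\end{proof}

We return to an arbitrary $M$ for a last application. For a finite group $G$, let $R^{\tau G}$ denote the
geometric fixed points of the Borel $G$-spectrum associated to $R$ with trivial action. Choose an element
$f$ of the Burnside ring of $G$ whose mark at $G$ is an integer $d > 0$ and whose other marks are zero. Then
$f^2 = df$, and $f$ maps to $d$ in $\pi_0 R^{\tau G}$. For $R = E$ and $G$ nonabelian, $R^{\tau G}$ vanishes,
by the splitting principle (cf.\ \cite{HKR}). Telescopically, we obtain:

\begin{corollary}\label{nonab}
Let $G$ be a nonabelian finite group.
\begin{enumerate}
\item The image of $f$ in $\pi_0 (L_{T(n)}M_N)^{hG}$ has additive order $p^{o(N)}$.
\item If $R$ is a $T(n)$-local ring which is $K(s)$-acyclic for $0 < s < n$, then $R^{\tau G} = 0$.
\end{enumerate}
\end{corollary}
\begin{proof}
The flag variety $X$ of a faithful complex representation is a finite $G$-complex whose isotropy groups
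are abelian, hence proper. So $f$ restricts to zero on each orbit of $X$, and is nilpotent in
$E^0(X_{hG})$. The map $E^0(BG) \to E^0(X_{hG})$ is injective by the projective bundle formula, so $f$ is
nilpotent in $E^0(BG)$. Kuhn's theorem gives $E^\vee((L_{T(n)}S)^{hG}) \simeq E^{hG}$. Thus $f$ is
quasi-nilpotent in $(L_{T(n)}S)^{hG}$ by Theorem~\ref{main}. Since $f^m = d^{m-1}f$, this proves 1.

For 2, Corollary~\ref{height} shows that some $j^{\otimes c}$ kills $R/p$. Therefore $R^{\tau G}/p$ is a
retract of $M_c \otimes R^{\tau G}/p$, which vanishes because $R^{\tau G}$ receives a ring map from
$R^{tG}$. Moreover, $j^{\otimes cN}$ kills $R^{hG}/p^N$. Write $d = p^e w$ with $w$ prime to $p$. As $f$ is
quasi-nilpotent in $R^{hG}$, for $m$ large there is a $y \in \pi_0 R^{hG}$ with $f^m = p^{(e+1)m} y$.
Multiplying by $f$, we get
$$p^{em} f \, (w^m - p^m y) = 0.$$
The last factor is invertible, since $R^{hG}$ is $p$-complete. So $f$ is torsion, and a power of $p$
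vanishes in $\pi_0 R^{\tau G}$. Together with $R^{\tau G}/p = 0$, this gives $R^{\tau G} = 0$.
\end{proof}

\begin{remark}\label{open}
The ring in Theorem~\ref{sharp} is very large. We do not know whether a non-nilpotent element killed by
$K(n)$-localization can occur in $L_{T(n)}S$ itself, or in a dualizable $T(n)$-local ring, when $n \geq 2$.
If none occurs in $(L_{T(n)}S)^{hG}$, then the element $f$ of Corollary~\ref{nonab} is torsion there, and
the bound $p^{o(N)}$ improves to a constant.
\end{remark}

\end{document}
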